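\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\tht}{\theta}
\newcommand{\ve}{\varepsilon}
\newcommand{\X}{\mathcal{X}}

\title[Continuous quasi-periodic Schr\"odinger cocycles]
{Positive Lyapunov exponents and an asymptotic mobility edge for continuous quasi-periodic Schr\"odinger cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V:\T^d\to\R$, $d\geq2$, be real-analytic, and let $\om\in\R^d$ be Diophantine (for $d=2$, rational independence suffices in (1) and (2) below). We study the Lyapunov exponent $\gamma_\la(E)$ of the equation
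$$
-y''+\la V(\tht+t\om)y=Ey
$$
for large $\la$. We obtain three main results:

(1) Uniformly for $e$ in compact sets that avoid an explicit set of exceptional levels of $V$,
$$
\gamma_\la(\la e)=\sqrt\la\int_{\T^d}(V-e)_+^{1/2}\,d\tht+o(\sqrt\la).
$$
This is a counterpart, for differential operators, of the theorem of Sorets and Spencer.

(2) There are no exceptional levels if $V$ is generic, or if $V=\cos2\pi\tht_1+\cos2\pi\tht_2$. If the minima of $V$ are isolated, there are none near $\min V$. If all critical points are isolated, there are only finitely many below any level $b<\max V$.

(3) When there are no exceptional levels, the operator has an asymptotic mobility edge at $\la\max V$. For every $\ve>0$ and all large $\la$, there is no absolutely continuous spectrum below $\la(\max V-\ve)$, while the spectrum above $\la(\max V+\ve)$ is purely absolutely continuous for almost every $\tht$.
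\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the family of operators
\begin{equation}\label{op}
(H_\tht y)(t)=-y''(t)+\la V(\tht+t\om)y(t),\qquad \tht\in\T^d=\R^d/\Z^d,
\end{equation}
on $L^2(\R)$. Here $d\geq2$, the function $V:\T^d\to\R$ is real-analytic and non-constant, the components of $\om\in\R^d$ are rationally independent, and the coupling constant $\la$ is large. The equation $H_\tht y=Ey$ generates a cocycle over the flow $\tht\mapsto\tht+t\om$. Its fiber maps are the matrices $A^t_E(\tht)\in SL(2,\R)$ that send $(y(0),y'(0))$ to $(y(t),y'(t))$, and its \emph{Lyapunov exponent} is
$$
\gamma_\la(E)=\lim_{t\to\infty}\frac1t\int_{\T^d}\log\|A_E^t(\tht)\|\,d\tht .
$$
On an interval of energies where $\gamma_\la>0$ there is no absolutely continuous spectrum. This holds for a.e.\ $\tht$ by the Ishii--Pastur theorem \cite{PF}, and then for all $\tht$ by \cite{LS}.

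For the difference operator, a large analytic potential makes the exponent positive at every energy \cite{He,SS}. Bjerkl\"ov \cite{Bj1} proved the same for $C^2$ potentials with two non-degenerate critical points. He proposed \cite[Remark 1(e)]{Bj1} that there should be an analogous result for \eqref{op}, valid for all energies in an interval containing the bottom of the spectrum.

For \eqref{op}, positivity cannot hold throughout the spectrum, since the spectrum is absolutely continuous at high energy \cite{DS,El}. One is therefore led to ask where the exponent is positive, and where the change takes place. Classical mechanics suggests an answer. A particle of energy $E<\la\max V$ is trapped between barriers, whereas a particle of energy $E>\la\max V$ is not. In the first case a wave function has to tunnel through each barrier, and one expects it to decay at the mean rate $\sqrt\la\,\Gamma(E/\la)$, where
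$$
\Gamma(e)=\int_{\T^d}(V(\tht)-e)_+^{1/2}\,d\tht,\qquad x_+=\max\{x,0\}.
$$
This prediction fails for periodic potentials, where all the wells between the barriers can resonate at once. We shall show that it is correct, at every energy, as soon as the classical action of the wells depends on the phase.

\bigskip
We need a definition. Let $e<\max V$ and $V(\tht)<e$. The \emph{well} $I(\tht,e)$ is the component of $\{t\in\R:V(\tht+t\om)<e\}$ that contains $0$. It is bounded, because the flow is minimal. We call it \emph{simple} if its endpoints are simple zeros of $t\mapsto V(\tht+t\om)-e$. Its \emph{action} is
$$
S(\tht,e)=\int_{I(\tht,e)}(e-V(\tht+t\om))^{1/2}\,dt .
$$
A level $e\in[\min V,\max V)$ is called \emph{exceptional} if one of the following holds:
\begin{itemize}
\item[(X1)] the critical points of $V$ on $\{V=e\}$ form a set of dimension $d-1$;
\item[(X2)] $S(\cdot,e)$ is constant on a non-empty open set of phases whose wells are simple.
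\end{itemize}
The set of exceptional levels is denoted by $\X=\X(V,\om)$. It does not depend on $\la$. We shall also use the Diophantine condition
\begin{equation}\label{DC}
|k\cdot\om|\geq\kappa|k|^{-\tau}\quad\text{for all }k\in\Z^d\setminus\{0\},
\end{equation}
where $\kappa>0$ and $\tau\geq1$ are constants.

\begin{thm}\label{thm1}
Assume that $d=2$, or that $\om$ satisfies \eqref{DC}. Then for every compact set $K\subset\R\setminus\X$,
$$
\lim_{\la\to\infty}\ \sup_{e\in K}\left|\frac{\gamma_\la(\la e)}{\sqrt\la}-\Gamma(e)\right|=0 .
$$
\end{thm}

Note that $\Gamma(e)>0$ exactly when $e<\max V$. The next theorem shows that exceptional levels are rare. For $\rho>0$, let $\mathcal A_\rho$ be the Banach space of real functions on $\T^d$ that extend holomorphically to $\{|\mathrm{Im}\,\tht_j|<\rho\}$ and continuously to its closure.

\begin{thm}\label{thm2}
Let $\om$ have rationally independent components.
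\begin{enumerate}
\item Let $\min V\leq b<\max V$, and assume that the critical points of $V$ in $\{V\leq b\}$ form a set of dimension at most $d-2$. Then $\X\cap(-\infty,b]$ is finite and does not contain $\min V$.
\item We have $\X=\emptyset$ for all $V$ in a residual subset of $\mathcal A_\rho$.
\item We have $\X=\emptyset$ if $d=2$ and $V(\tht)=\cos2\pi\tht_1+\cos2\pi\tht_2$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor1}
Let $\om$ be as in Theorem \ref{thm1}. Assume that the set where $V$ attains its minimum has dimension at most $d-2$; for example, it may be any finite set. Then there are $b>\min V$ and $c>0$ such that, for all large $\la$,
$$
\gamma_\la(E)\geq c\sqrt\la\quad\text{for all }E\leq\la b .
$$
If $\X=\emptyset$, one can take any $b<\max V$.
\end{cor}

\begin{thm}\label{thm3}
Assume that $\om$ satisfies \eqref{DC} and that $\X=\emptyset$. For every $\ve>0$ there is a $\la_0=\la_0(V,\om,\ve)$ such that the following hold for $\la>\la_0$.
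\begin{enumerate}
\item For every $\tht$, the operator $H_\tht$ has no absolutely continuous spectrum in the interval $(-\infty,\la(\max V-\ve))$.
\item For a.e.\ $\tht$, the spectrum of $H_\tht$ in $(\la(\max V+\ve),\infty)$ is purely absolutely continuous.
\end{enumerate}
Moreover, as $\la\to\infty$,
$$
\inf\sigma(H_\tht)=\la\min V+o(\la)\quad\text{and}\quad\inf\sigma_{ac}(H_\tht)=\la\max V+o(\la).
$$
\end{thm}

\begin{rem}\label{rem1}
a) Corollary \ref{cor1} gives the statement proposed in \cite{Bj1}, in the analytic class and for any number of frequencies. The minima may be multiple and degenerate. As in \cite{Bj1}, positivity of the exponent implies that the projective action of the cocycle has exactly two ergodic probability measures.

b) Some hypothesis on $V$ is necessary. If $V$ depends only on $\tht_1$, then every level is exceptional and $\gamma_\la$ vanishes on the whole spectrum. We do not know whether the formula in Theorem \ref{thm1} can fail at an isolated exceptional level. Nor do we describe the spectrum within distance $o(\la)$ of $\la\max V$.

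c) Binder, Kinzebulatov and Voda \cite{BKV} proved Anderson localization for \eqref{op}, for almost all phases and almost all Diophantine frequencies, under the hypothesis that the exponent is positive. Theorem \ref{thm1} supplies that hypothesis; see Remark \ref{rem2} for the uniformity in $\om$.

d) Part (2) of Theorem \ref{thm3} does not use the assumption $\X=\emptyset$. It follows from Eliasson's theorem \cite{El} after a classical change of variables. The main new content is in the range below $\la\max V$.
\end{rem}

\bigskip
Let us place these results among earlier ones. On the lattice, positivity at all energies was proved by Herman \cite{He} for trigonometric polynomials, and by Sorets and Spencer \cite{SS} for analytic potentials. The case of several frequencies is treated in \cite{BG,GS,Bo}, sharp asymptotics are given in \cite{HM}, and $C^2$ potentials of cosine type are the subject of \cite{Bj1,WZ}. Bounds that allow a small set of exceptional energies follow from the Thouless formula in much greater generality; see, for example, \cite{ShS}. The difficulty is always to reach every energy, since a set of energies of small measure may contain a whole piece of the spectrum.

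Much less has been established for \eqref{op}. Fr\"ohlich, Spencer and Wittwer \cite{FSW} proved localization near the bottom of the spectrum for the potential in Theorem \ref{thm2}(3). For a potential of this form, Sorets and Spencer \cite{SS} obtained positive exponents on certain intervals of energies. Bjerkl\"ov \cite{Bj2} proved positivity near the bottom of the spectrum for a class of analytic potentials, but not for all energies there. In the opposite direction, he gave examples of arbitrarily large analytic potentials whose exponent vanishes at certain energies \cite{Bj3}. Fedotov and Klopp \cite{FK} found asymptotic mobility edges, and formulae for the exponent in terms of tunnelling actions, for a periodic operator with an adiabatic perturbation. Specially constructed potentials with both spectral types appear in \cite{YZ}. To our knowledge, positivity at all energies up to $\la(\max V-\ve)$ was not known for any $V$.

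Several of our tools are borrowed. The passage from one scale to the next is the scheme of Goldstein and Schlag \cite{GS}, based on their avalanche principle; we run it with constants independent of $\la$. For $d=2$ we move the phase to a suitable complex line, an idea which goes back to \cite{SS} and was used for general cocycles in \cite{AJS}. What has to be added is the estimate on the first scale at an arbitrary energy, together with the analysis of the set $\X$.

\bigskip
Section \ref{basic} contains notation and elementary estimates. The induction on scales is carried out in Section \ref{induction}. Theorems \ref{thm1} and \ref{thm3} and Corollary \ref{cor1} are proved in Section \ref{proofs}. Appendix \ref{appA} collects the facts about matrix products and subharmonic functions that we use. Appendix \ref{appB} is geometric and contains the proof of Theorem \ref{thm2}.

\section{Notations and basic estimates}\label{basic}

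\subsection{Some notations}
Put $h=\la^{-1/2}$ and $e=E/\la$. The eigenvalue equation becomes
\begin{equation}\label{ode}
h^2y''=q(t)y,\qquad q(t)=V(\tht+t\om)-e .
\end{equation}
We write $Y=(y,hy')$. We denote by $M_{[a,b]}=M_{[a,b]}(\tht)$ the matrix that sends $Y(a)$ to $Y(b)$, and we set $M_T=M_{[0,T]}$. These matrices have determinant one, so each has the same norm as its inverse.

Fix $\rho\in(0,1/2)$ such that $V$ is holomorphic and bounded on the strip $\{|\mathrm{Im}\,\tht_j|<2\rho\}$. Throughout, $0<h\leq1$ and $e$ lies in a fixed bounded interval. The letter $C$ denotes constants that may depend on $V$, $\om$ and this interval, but not on $h$, $e$ or $T$. Define
$$
u_T(\tht)=\frac hT\log\|M_T(\tht)\|,\qquad L_T=\int_{\T^d}u_T\,d\tht,\qquad D_T=L_T-L_{2T}.
$$
By subadditivity $D_T\geq0$, and
$$
L:=\lim_{T\to\infty}L_T=\inf_TL_T=h\gamma_\la(E).
$$
The function $u_T$ is continuous and plurisubharmonic on the strip. Gronwall's inequality gives $\|M_{[a,b]}\|\leq\exp(C|b-a|/h)$ there. Hence, on the whole strip and for all real $t$,
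\begin{equation}\label{bounds}
0\leq u_T\leq C,\qquad |u_T(\tht+t\om)-u_T(\tht)|\leq C|t|/T .
\end{equation}

The pairs $(\tht,e)$ whose well is simple form an open set $\Omega$. The action $S$ is real-analytic on $\Omega$. Indeed, the endpoints $t_\pm$ of a simple well depend analytically on $(\tht,e)$, and $e-V(\tht+t\om)$ equals $(t-t_-)(t_+-t)$ times a positive analytic function. It then suffices to map $[t_-,t_+]$ affinely onto $[-1,1]$.

\subsection{Basic lemmas and estimates}
The first lemma is all that we need from WKB theory. It involves no connection formula at turning points.

\begin{lem}\label{wkb}
Let $q_*\in C^1([a,b],\R)$ and $\ve>0$. There is a $\delta>0$ such that the following hold for the equation $h^2y''=qy$ whenever $h<\delta$ and $\|q-q_*\|_{C^1}<\delta$.
\begin{enumerate}
\item Here $q$ may be complex. For $a\leq s<t\leq b$,
$$
h\log\|M_{[s,t]}\|\leq\int_s^t(q_*)_+^{1/2}+\ve .
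$$
\item If $q$ is real, $q_*>0$ on $[a,b]$, and $y$ is a real solution with $y(a)=hy'(a)\neq0$, then
$$
h\log\frac{|Y(b)|}{|Y(a)|}\geq\int_a^bq_*^{1/2}-\ve .
$$
\item If $q$ is real, the number $n$ of zeros in $[a,b]$ of a non-trivial real solution satisfies
$$
\Big|\pi hn-\int_a^b(-q_*)_+^{1/2}\Big|\leq\ve .
$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $\eta>0$ put $p=(q_*^2+\eta^2)^{1/4}$ and $N^2=p^2|y|^2+|hy'|^2$. Differentiating, and using $2p|y||hy'|\leq N^2$, we get
$$
(\log N)'\leq\frac{|p'|}p+\frac{|q+p^2|}{2ph}.
$$
We have $0\leq q_*+p^2\leq2(q_*)_++\eta$ and $p^2\geq\max\{|q_*|,\eta\}$. So if $|q-q_*|\leq\eta$, the last term is at most $((q_*)_+^{1/2}+\eta^{1/2})/h$. The norms $N$ and $|Y|$ are comparable, with constants depending only on $q_*$ and $\eta$. Now choose first $\eta$ and then $\delta$.

(2) We may assume that $y(a)>0$. Since $q>0$, both $y$ and $y'$ stay positive. Put $p=q^{1/2}$ and $z=py+hy'$. Then $z$ is comparable to $|Y|$, and $z'=pz/h+p'y$. Thus $(\log z)'\geq p/h-|p'|/p$, and the claim follows by integration.

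(3) Consider a subinterval of length $\ell$ on which $m_1\leq-q\leq m_2$. By Sturm's comparison theorem, the number of zeros in it lies between $\ell(m_1)_+^{1/2}/(\pi h)-1$ and $\ell(m_2)_+^{1/2}/(\pi h)+1$. Sum over a fixed, sufficiently fine partition of $[a,b]$.
\end{proof}

By compactness, $\delta$ can be chosen uniformly when $q_*$ ranges over a compact subset of $C^1$.

\begin{lem}\label{sard}
Assume that the critical points of $V$ on $\{V=e\}$ form a set of dimension at most $d-2$. Then, for a.e.\ $\tht\in\T^d$, all real zeros of $t\mapsto V(\tht+t\om)-e$ are simple.
\end{lem}

\begin{proof}
The orbits through the critical points on $\{V=e\}$ form a null set, by the assumption on the dimension. Let $Z$ be the regular part of $\{V=e\}$. The map $Z\times\R\to\T^d$, $(x,t)\mapsto x-t\om$, is singular at $(x,t)$ exactly when $\om$ is tangent to $Z$ at $x$. Its critical values form a null set by Sard's theorem.
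\end{proof}

\section{The induction}\label{induction}

\subsection{A few comments on the approach}
An orbit of the flow passes alternately through barriers, where $q>0$, and wells, where $q<0$. The transfer matrix of a barrier is hyperbolic, with norm about $\exp(h^{-1}\int q^{1/2})$. The matrix of a well has norm $\exp(o(1/h))$, but it rotates directions through an angle of order $1/h$. Growth is lost if the well turns the expanded direction of one barrier exponentially close to the contracted direction of the next. For any given phase, this does happen at some energies.

We keep the energy fixed and vary the phase instead. If the action of a well is not locally constant, then an arbitrarily small change of phase changes the angle of rotation by much more than $\pi$. So every small cube of phases contains \emph{one} phase at which the well does no harm. At this phase the norm of the transfer matrix across the two barriers almost attains an upper bound which is valid on a complex neighborhood of the cube. Subharmonicity then forces it to be almost maximal at \emph{most} phases in the cube. In this way all the wells on a finite piece of orbit can be handled simultaneously. This is the base case.

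The inductive step goes from a time $T$ to infinite time. Since \eqref{bounds} is uniform in $h$, the starting time $T$ can be chosen before $h$, and this is why a purely qualitative base case is enough.

\subsection{The base case}

\begin{prop}\label{base}
Let $e\notin\X$ and $T>0$. If $h_k\to0$ and $e_k\to e$, then $L_T$, evaluated at $(h_k,e_k)$, tends to $\Gamma(e)$.
\end{prop}

\begin{proof}
All transfer matrices in this proof are taken at $(h_k,e_k)$, and we write $h$ for $h_k$. Put
$$
G(\tht)=\int_0^T(V(\tht+t\om)-e)_+^{1/2}dt,\qquad \Delta_k(\tht)=G(\tht)-h\log\|M_T(\tht)\| .
$$
Then $\int G=T\Gamma(e)$, so we must show that $\int\Delta_k\to0$. We have $\Delta_k\leq G$. By Lemma \ref{wkb}(1), we also have $\Delta_k\geq-o(1)$ uniformly on $\T^d$. This settles the case $e\geq\max V$, where $G=0$.

Let $e<\max V$. By Lemma \ref{sard}, almost every $\tht_*$ has the property that $q_*(t)=V(\tht_*+t\om)-e$ has only simple zeros and does not vanish at $0$ or $T$. We claim that for such a $\tht_*$ and any $\ve>0$, every sufficiently small cube $Q\subset\T^d$ centered at $\tht_*$ satisfies
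\begin{equation}\label{claim}
\limsup_{k\to\infty}\frac1{|Q|}\int_Q\Delta_k\,d\tht\leq\ve .
\end{equation}
This suffices. By Vitali's covering theorem, finitely many disjoint cubes of this kind cover $\T^d$ up to a set of measure $\ve$, and on that set we use $\Delta_k\leq G$.

\medskip
\noindent\emph{Step 1 (the barriers).}
Let $J_1,\dots,J_m$ be the components of $\{t\in[0,T]:q_*(t)>0\}$, ordered from left to right. If $m=0$, then $G(\tht_*)=0$ and \eqref{claim} follows from the continuity of $G$. Otherwise put $G_j=\int_{J_j}q_*^{1/2}>0$, so that $G(\tht_*)=\sum G_j$.

Let $\eta\in(0,1)$ satisfy $12\sqrt\eta<\min G_j$. Choose intervals $[a_j,b_j]\subset J_j$ with
$$
\sum_{j=1}^m\Big(G_j-\int_{a_j}^{b_j}q_*^{1/2}\Big)<\eta .
$$
Set $b_0=0$ and $A_j=M_{[b_{j-1},b_j]}$. Let $Q$ be the cube of half-side $r$ centered at $\tht_*$, and let $P\subset\C^d$ be the polydisc of radius $2r$ with the same center.

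If $r$ is small and $k$ is large, then $|G-G(\tht_*)|<\eta$ on $Q$, and Lemma \ref{wkb} with error $\eta$ gives the following.
\begin{itemize}
\item[(a)] On $P$, the matrices of the intervals $[b_{j-1},a_j]$ and $[b_m,T]$ have norm at most $\exp(2\eta/h)$.
\item[(b)] On $P$, we have $h\log\|A_j\|\leq G_j+2\eta$ and $h\log\|A_{j+1}A_j\|\leq G_j+G_{j+1}+2\eta$.
\item[(c)] On $Q$, the matrix $M_{[a_j,b_j]}$ expands the vector $(1,1)$ by a factor of at least $\exp((G_j-2\eta)/h)$.
\end{itemize}
From (a) and (c) we obtain
\begin{equation}\label{single}
h\log\|A_j\|\geq G_j-4\eta\quad\text{on }Q .
\end{equation}

\medskip
\noindent\emph{Step 2 (one good phase for each well).}
Fix $j<m$. Between $J_j$ and $J_{j+1}$ there is exactly one well of $q_*$, and it is simple. Let $t_0$ be a point in it. If $r$ is small, then for $\tht\in Q$,
$$
F(\tht):=\int_{a_j}^{a_{j+1}}(e-V(\tht+t\om))_+^{1/2}dt=S(\tht+t_0\om,e).
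$$
Since (X2) does not hold, there are $\tht',\tht''\in Q$ with $F(\tht')\neq F(\tht'')$.

For $\tht\in Q$, let $y$ be the solution with $Y(a_j)=(1,1)$. Follow the argument of $hy'+iy$ continuously from the value $\pi/4$ at $t=a_j$, and let $\phi(\tht)$ be its value at $t=a_{j+1}$. The function $\phi$ is continuous on $Q$. The argument crosses the multiples of $\pi$ only upwards, and it does so exactly at the zeros of $y$. So Lemma \ref{wkb}(3), applied at $\tht'$ and at $\tht''$, gives
$$
h(\phi(\tht')-\phi(\tht''))\to F(\tht')-F(\tht'')\neq0 .
$$
Hence, for all large $k$, there is a point $\tht_k$ on the segment from $\tht'$ to $\tht''$ at which $\phi\in\pi/4+\pi\Z$. At this phase $Y(a_{j+1})$ is a multiple of $(1,1)$, so (c) applies on both $[a_j,b_j]$ and $[a_{j+1},b_{j+1}]$. Using (a) on $[b_{j-1},a_j]$ and on $[b_j,a_{j+1}]$, we find that
\begin{equation}\label{onepoint}
h\log\|A_{j+1}A_j\|\geq G_j+G_{j+1}-8\eta\quad\text{at }\tht_k .
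\end{equation}

\medskip
\noindent\emph{Step 3 (most phases are good for all wells).}
Put
$$
v_j=G_j+G_{j+1}+2\eta-h\log\|A_{j+1}A_j\| .
$$
By (b), $v_j\geq0$ on $P$, and $-v_j$ is plurisubharmonic there. By \eqref{onepoint}, $\min_Qv_j\leq10\eta$. Lemma \ref{harnack} shows that the mean of $v_j$ over $Q$ is at most $C\eta$. Therefore, outside a subset of $Q$ of measure at most $Cm\sqrt\eta\,|Q|$, we have $v_j\leq\sqrt\eta$ for all $j<m$.

At such phases, (b) gives
$$
h\log\frac{\|A_{j+1}\|\|A_j\|}{\|A_{j+1}A_j\|}\leq2\eta+\sqrt\eta\leq3\sqrt\eta .
$$
By \eqref{single} and the choice of $\eta$, Lemma \ref{AP} applies for large $k$ with $\mu=\exp(\min G_j/(2h))$. It yields
$$
h\log\|A_m\cdots A_1\|\geq\sum_{j=1}^mG_j-4m\eta-3m\sqrt\eta-2mh .
$$
For $m=1$ this is just \eqref{single}. Using (a) on $[b_m,T]$, we conclude that $\Delta_k\leq Cm\sqrt\eta$ at these phases when $k$ is large. On the rest of $Q$ we have $\Delta_k\leq\max G$. Since $m$ does not depend on $\eta$, we obtain \eqref{claim} by taking $\eta$ small.
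\end{proof}

\subsection{The inductive step}

\begin{prop}\label{step}
Assume that $d=2$, or that $\om$ satisfies \eqref{DC}. For all $g,\ve>0$ there is a $T_*$, independent of $h$ and $e$, with the following property. If $T\geq T_*$, $L_T\geq2g$ and $D_T\leq g/10$, then
$$
L\geq L_T-2D_T-\ve .
$$
\end{prop}

Both cases rest on the following consequence of the avalanche principle.

\begin{lem}\label{chain}
Let $T\geq5/g$, $L_T\geq g$ and $D_T\leq g/10$. Let $\tht$ be a real or complex phase in the strip, let $n\geq2$, and put $\tht^j=\tht+jT\om$. Assume that
\begin{equation}\label{good}
|u_T(\tht^j)-L_T|\leq g/100\quad\text{and}\quad|u_{2T}(\tht^j)-L_{2T}|\leq g/100\qquad(0\leq j<n).
\end{equation}
Then, with an error of at most $2/T$,
\begin{equation}\label{expansion}
u_{nT}(\tht)\approx\frac1n\sum_{j=0}^{n-1}u_T(\tht^j)-\frac1n\sum_{j=0}^{n-2}\big(u_T(\tht^j)+u_T(\tht^{j+1})-2u_{2T}(\tht^j)\big).
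\end{equation}
\end{lem}

\begin{proof}
Apply Lemma \ref{AP} to the matrices $M_T(\tht^j)$, with $\mu=\exp(0.99gT/h)\geq100$. Each term of the second sum is at most $2D_T+0.04g\leq0.24g$, which is less than $(h/T)\log\mu^{1/2}$. So the hypotheses of that lemma hold. Multiply its conclusion by $h/(nT)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
\emph{Case I: $\om$ satisfies \eqref{DC}.}
Put $a=1/(2\tau+1)$. We first show that
\begin{equation}\label{L2}
\int_{\T^d}|u_T-L_T|^2\,d\tht\leq CT^{-2a}\qquad(T\geq1).
\end{equation}
By \eqref{bounds} and Parseval's identity, $\sum_k|k\cdot\om|^2|\hat u_T(k)|^2\leq CT^{-2}$. So the modes with $0<|k|\leq R$ contribute at most $CR^{2\tau}T^{-2}$ to the left side of \eqref{L2}. Next apply Lemma \ref{sh}(1) in one variable at a time, keeping the other variables real. This shows that the modes with $|k|>R$ contribute at most $C/R$. Taking $R=T^{2a}$ gives \eqref{L2}.

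Suppose now that $T$ is large, $L_T\geq g$ and $D_T\leq g/10$. Let $N=\lceil T^a\rceil$ and $n\in\{N,2N\}$. We write $C_g$ for constants that may also depend on $g$. By \eqref{L2} and Chebyshev's inequality, \eqref{good} fails only on a set of real phases of measure at most $C_gnT^{-2a}\leq C_gT^{-a}$. Both sides of \eqref{expansion} are bounded by $C$ everywhere. Integrating over $\T^d$, we get
$$
\big|L_{nT}-L_T+2(1-1/n)D_T\big|\leq C_gT^{-a}.
$$
Using this for $n=N$ and for $n=2N$, we find
\begin{equation}\label{recursion}
L_{NT}\geq L_T-2D_T-C_gT^{-a},\qquad D_{NT}\leq D_T/N+C_gT^{-a}\leq C_gT^{-a}.
\end{equation}

Start from a time $T_0=T$ as in the proposition, and define $T_{j+1}=\lceil T_j^a\rceil T_j$. For large $T$ we have $\sum_jT_j^{-a}\leq2T^{-a}$. By induction, \eqref{recursion} gives, for all $j\geq1$,
$$
D_{T_j}\leq C_gT_{j-1}^{-a}\leq g/10,\qquad L_{T_j}\geq L_T-2D_T-C_g\sum_{i<j}T_i^{-a}\geq g .
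$$
In particular, the hypotheses for \eqref{recursion} hold on every scale. Letting $j\to\infty$, we obtain $L\geq L_T-2D_T-C_gT^{-a}$.

\medskip
\emph{Case II: $d=2$.}
The number $\beta=\om_2/\om_1$ is irrational. For $s\geq T$, let $f_s(z)=u_s(0,z)$, and let $m_s(y)$ be the mean of $f_s$ over the line $\mathrm{Im}\,z=y$. By \eqref{bounds},
\begin{equation}\label{ai}
|f_s(z+\beta)-f_s(z)|\leq C/s .
\end{equation}
The flow carries each point of the torus $\T^2+(0,iy)$ in bounded time to a point $(0,x+iy)$, and this changes $u_s$ by at most $C/s$. In particular $|m_s(0)-L_s|\leq C/s$. By Lemma \ref{sh}(2), it follows that
\begin{equation}\label{means}
|m_s(y)-L_s|\leq C|y|+C/s\qquad(|y|\leq\rho).
\end{equation}

Let $\delta>0$ be small, let $r=\delta^2$, and let $f_s^r(z)$ be the mean of $f_s$ over the disc of radius $r$ centered at $z$. By Lemma \ref{sh}(3), there is a $y\in(0,\delta)$ such that
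$$
f_s\leq f_s^r\leq f_s+C\delta\quad\text{on the line }\mathrm{Im}\,z=y,\quad\text{for both }s=T\text{ and }s=2T.
$$
The function $f_s^r$ is $(C/r)$-Lipschitz and satisfies \eqref{ai}. Choose $n_0$ so that the points $j\beta$, $0\leq j\leq n_0$, are $\delta r$-dense in $\T$. Then $f_s^r$ oscillates by at most $C\delta+Cn_0/T$ on the line. Together with \eqref{means}, this shows that for $T\geq(n_0+1)/\delta$,
$$
|u_T-L_T|\leq C\delta\quad\text{and}\quad|u_{2T}-L_{2T}|\leq C\delta\quad\text{everywhere on }\T^2+(0,iy).
$$

This torus is invariant under the flow. If $C\delta\leq g/100$, then \eqref{good} holds on it for every $n$, and Lemma \ref{chain} gives $u_{nT}\geq L_T-2D_T-C\delta$ there. Hence $m_{nT}(y)\geq L_T-2D_T-C\delta$. We now apply \eqref{means} with $s=nT$ and let $n\to\infty$. The result is $L\geq L_T-2D_T-C\delta$, and it remains to choose $\delta$ small.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm3}}\label{proofs}

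\begin{proof}[Proof of Theorem \ref{thm1}]
The set $K$ is compact and $\Gamma$ is continuous. So it is enough to show that $L\to\Gamma(e)$ along any sequence $h_k\to0$, $e_k\to e\in K$.

Since $L\leq L_1$, Proposition \ref{base} gives $\limsup L\leq\Gamma(e)$. If $\Gamma(e)=0$, we are done. Otherwise let $g=\Gamma(e)/3$ and $\ve>0$, and fix $T=T_*$ as in Proposition \ref{step}. By Proposition \ref{base}, $L_T\to\Gamma(e)$ and $D_T\to0$. Thus Proposition \ref{step} applies for all large $k$, and $\liminf L\geq\Gamma(e)-\ve$.
\end{proof}

\begin{rem}\label{rem2}
One can also let the frequency vary along a sequence $\om_k\to\om$, provided that all $\om_k$ satisfy \eqref{DC} with the same $\kappa$ and $\tau$, and that $e\notin\X(V,\om)$. Indeed, Proposition \ref{base} uses only the $C^1$ convergence of the coefficients $q$ on $[0,T]$, and the constants in Case I are uniform for such frequencies. For the potential in Theorem \ref{thm2}(3), the convergence in Theorem \ref{thm1} is therefore uniform over all $\om$ in a bounded set that satisfy \eqref{DC}.
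\end{rem}

\begin{proof}[Proof of Corollary \ref{cor1}]
An analytic function on $\T^d$ has finitely many critical values. Hence Theorem \ref{thm2}(1) applies with some $b>\min V$. After decreasing $b$, we have $\X\cap(-\infty,b]=\emptyset$. Now use Theorem \ref{thm1} with $K=[\min V-1,b]$. For $E<\la(\min V-1)$, comparison with a constant potential gives $\gamma_\la(E)\geq\sqrt\la$. If $\X=\emptyset$, the same argument works for every $b<\max V$.
\end{proof}

For Theorem \ref{thm3} we need the rotation number $\alpha(E)$. It is $\pi$ times the mean number of zeros per unit length of a real solution of $H_\tht y=Ey$. It is continuous and non-decreasing in $E$, the spectrum is the support of $d\alpha$, and $d\alpha/\pi$ is the density of states measure \cite{JM}. In particular, if $B$ is a Borel set with $d\alpha(B)=0$, then the spectral projection of $H_\tht$ onto $B$ vanishes for a.e.\ $\tht$ \cite{PF}.

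We also use the following consequence of Eliasson's reducibility theorem \cite[Theorem A]{El}.

\begin{quote}
Let $\om$ satisfy \eqref{DC}. There is a Lebesgue null set $\mathcal N\subset\R$, and for all $r,R>0$ there is an $E_0=E_0(\om,r,R)$, with the following property. Let $U\in\mathcal A_r$ have norm at most $R$, and let $\widetilde E>E_0$. If the rotation number of
\begin{equation}\label{liou}
-z''(s)+U(\tht+s\om)z(s)=\widetilde Ez(s)
\end{equation}
does not belong to $\mathcal N$, then all solutions of \eqref{liou} are bounded on $\R$, for every $\tht$.
\end{quote}
Here $\mathcal N$ consists of $0$ and the numbers that are not Diophantine with respect to $\om$. For all other rotation numbers, the equation is reducible to a constant elliptic system.

\begin{proof}[Proof of Theorem \ref{thm3}]
Part (1) follows from Corollary \ref{cor1} and the results of \cite{PF,LS} quoted in the introduction.

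To prove (2), let $E=\la e$ with $e>\max V+\ve$. Put
$$
c=\int_{\T^d}(e-V)^{1/2}d\tht,\qquad w=(e-V)^{1/2}/c .
$$
The function $w$ is positive and analytic, and its mean is one. By \eqref{DC}, there is an analytic function $\varphi$ with mean zero such that $\partial_\om\varphi=w-1$. Define $\Psi(\tht)=\tht+\varphi(\tht)\om$. This map is homotopic to the identity and has Jacobian $w>0$, so it is an analytic diffeomorphism of $\T^d$. Moreover,
$$
\Psi(\tht+t\om)=\Psi(\tht)+s\om,\qquad\text{where}\quad s=\int_0^tw(\tht+t'\om)\,dt'=t+O(1).
$$
The Liouville substitution $z(s)=w(\tht+t\om)^{1/2}y(t)$ transforms $H_\tht y=Ey$ into \eqref{liou}, with phase $\Psi(\tht)$ and with
$$
\widetilde E=\la c^2\geq\la\ve,\qquad U\circ\Psi=-w^{-3/2}\,\partial_\om^2(w^{-1/2}).
$$
It preserves the rotation number and the boundedness of solutions.

The functions $w$, $\varphi$, $\Psi^{-1}$ and $U$ do not depend on $\la$. They are jointly analytic in $\tht$ and in the parameter $(e-\min V)^{-1}$, as this parameter ranges over the compact interval $[0,(\max V-\min V+\ve)^{-1}]$. Therefore $U$ stays in a bounded subset of a fixed space $\mathcal A_r$.

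It follows that, for large $\la$, all solutions of $H_\tht y=Ey$ are bounded whenever $E>\la(\max V+\ve)$ and $\alpha(E)\notin\mathcal N$. On a set of energies where all solutions are bounded, the spectral measures of a Schr\"odinger operator with bounded potential are absolutely continuous \cite{Gi,Si}. The remaining energies lie in $\alpha^{-1}(\mathcal N)$. This set has $d\alpha$-measure zero, because $\alpha$ is continuous and monotone. So its spectral projection vanishes for a.e.\ $\tht$, and (2) is proved.

Finally, we apply Lemma \ref{wkb}(3) on consecutive unit intervals. This gives, for each fixed $e$,
$$
\la^{-1/2}\alpha(\la e)\to\int_{\T^d}(e-V)_+^{1/2}d\tht\quad\text{as }\la\to\infty .
$$
The limit is strictly increasing for $e\geq\min V$. Hence, if $\min V\leq e_1<e_2$, the interval $(\la e_1,\la e_2)$ meets the spectrum for all large $\la$. We also have $H_\tht\geq\la\min V$, and $\sigma_{ac}(H_\tht)$ does not depend on $\tht$ \cite{LS}. Together with (1) and (2), these facts give the two asymptotic formulae.
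\end{proof}

\appendix

\section{}\label{appA}

We collect here three standard facts, in the forms used above. The first is a crude version of the avalanche principle of \cite{GS}, with no restriction on the number of factors.

\begin{lem}\label{AP}
Let $A_1,\dots,A_n\in SL(2,\C)$, where $n\geq2$, and let $\mu\geq100$. Assume that, for all $j$,
$$
\|A_j\|\geq\mu\quad\text{and}\quad\beta_j:=\frac{\|A_{j+1}A_j\|}{\|A_{j+1}\|\|A_j\|}\geq\mu^{-1/2}.
$$
Then
$$
\Big|\log\|A_n\cdots A_1\|-\sum_{j=1}^n\log\|A_j\|-\sum_{j=1}^{n-1}\log\beta_j\Big|\leq2n .
$$
\end{lem}

\begin{proof}
Write $A_j=U_jB_jW_j$, where $U_j$ and $W_j$ are unitary, $B_j=\mathrm{diag}(\mu_j,\mu_j^{-1})$ and $\mu_j=\|A_j\|$. Put $R_j=W_{j+1}U_j$. The product $A_n\cdots A_1$ has the same norm as $B=B_nR_{n-1}\cdots R_1B_1$. Inspecting the entries of $B_{j+1}R_jB_j$, we see that the upper left entry of $R_j$ has modulus within $2\mu^{-2}$ of $\beta_j$.

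Let $v$ belong to the cone $|v_2|\leq|v_1|/\mu$. The first coordinate of $R_jv$ then has modulus between $\beta_j|v_1|/2$ and $2\beta_j|v_1|$, and the second has modulus at most $2|v_1|$. Since $4\mu^{-3/2}\leq\mu^{-1}$, the vector $B_{j+1}R_jv$ lies in the cone again. The modulus of the first coordinate has been multiplied by $\mu_{j+1}\beta_j$, up to a factor in $[1/2,2]$.

Both $B_1(1,0)$ and $B_1(1,1)$ lie in the cone. Hence $|B(1,0)|$ and $|B(1,1)|$ lie between $2^{-n}\Pi$ and $2^n\Pi$, where $\Pi=\prod\mu_j\prod\beta_j$. It follows that $2^{-n}\Pi\leq\|B\|\leq3\cdot2^n\Pi$.
\end{proof}

\begin{lem}\label{harnack}
Let $Q$ be a real cube of half-side $r$, and let $P\subset\C^d$ be the concentric polydisc of radius $2r$. If $v\geq0$ is continuous on $P$ and $-v$ is plurisubharmonic, then
$$
\frac1{|Q|}\int_Qv\leq C_d\min_Qv .
$$
\end{lem}

\begin{proof}
We may assume that $r=1$ and that the center is $0$. Let first $d=1$. By the Riesz decomposition, $v$ is the sum of a non-negative harmonic function and a Green potential $\int\mathcal G(\cdot,\zeta)\,d\nu(\zeta)$ in the disc $|z|<2$, where $\nu\geq0$. The harmonic part is handled by Harnack's inequality. For the potential, we use the elementary bounds
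$$
\int_{-1}^1\mathcal G(x,\zeta)\,dx\leq C(2-|\zeta|)\quad\text{and}\quad 2-|\zeta|\leq C\,\mathcal G(x_0,\zeta)\quad(x_0\in[-1,1]).
$$
Thus $\int_{-1}^1v\leq Cv(x_0)$ for every $x_0\in[-1,1]$. For $d>1$, apply this inequality in each variable in turn.
\end{proof}

\begin{lem}\label{sh}
Let $f$ be continuous, subharmonic and $1$-periodic on $|\mathrm{Im}\,z|<2\rho$, with $0\leq f\leq R$. There is a constant $C=C(R,\rho)$ such that the following hold.
\begin{enumerate}
\item The Fourier coefficients of $f|_\R$ satisfy $|\hat f(k)|\leq C/|k|$ for $k\neq0$.
\item The mean of $f$ over the line $\mathrm{Im}\,z=y$ is a $C$-Lipschitz function of $y\in[-\rho,\rho]$.
\item For $r<\rho/2$, the mean $f^r$ of $f$ over discs of radius $r$ satisfies $f^r\geq f$ and
$$
\int_{-\rho}^\rho\sup_{x\in\R}(f^r-f)(x+iy)\,dy\leq Cr .
$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\nu=\Delta f/2\pi$. Testing against a cut-off function shows that $\nu$ has mass at most $C$ on one period $\Sigma$ of the strip $|\mathrm{Im}\,z|\leq3\rho/2$.

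(1) Let $f_k(y)$ be the $k$th Fourier coefficient of $f(\cdot+iy)$. Then $f_k''-4\pi^2k^2f_k$ is a measure of total variation at most $C$ on $[-\rho,\rho]$. The Dirichlet Green function of this operator is bounded by $1/(4\pi|k|)$, and $|f_k(\pm\rho)|\leq R$. Hence $|f_k(0)|\leq C/|k|+C\exp(-2\pi|k|\rho)$.

(2) The mean is a bounded convex function of $y\in(-2\rho,2\rho)$.

(3) By Jensen's formula, at $z=x+iy$ we have
$$
0\leq(f^r-f)(z)\leq\int\log^+\frac r{|z-\zeta|}\,d\nu(\zeta)\leq\int_\Sigma\log^+\frac r{|y-\mathrm{Im}\,\zeta|}\,d\nu(\zeta).
$$
The last expression does not depend on $x$, and its integral with respect to $y$ is at most $2r\nu(\Sigma)$.
\end{proof}

\section{}\label{appB}

In this appendix we study the exceptional levels and prove Theorem \ref{thm2}.

\begin{proof}[Proof of Theorem \ref{thm2}(1)]
By assumption, (X1) does not occur for $e\leq b$. There are no wells at the level $\min V$, so $\min V\notin\X$. Since the flow is minimal, all wells at levels $e\leq b$ have length less than some $T_0$.

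For $\tht\in[0,1]^d$ and $e\in[\min V,b]$, the action $S(\tht,e)$ is the area of the region
$$
\{(t,p):t\in I(\tht,e),\ p>0,\ p^2<e-V(\tht+t\om)\}.
$$
These regions form a bounded subanalytic family. By a theorem of Comte, Lion and Rolin \cite{CLR}, the volume in such a family is a polynomial in subanalytic functions and their logarithms. So $S$ is definable in the structure $\R_{\mathrm{an},\exp}$, which is o-minimal \cite{DM}. Condition (X2) is a first-order statement about $S$ and the subanalytic set $\Omega$. Consequently, $\X\cap(-\infty,b]$ is a finite union of points and intervals. We have to rule out intervals.

Suppose that uncountably many levels $e<b$ satisfy (X2). For each of them there is an open box $O\times J\subset\Omega$ with rational vertices such that $e\in J\subset(-\infty,b)$ and $S(\cdot,e)$ is constant on $O$. Uncountably many levels share the same box. By analyticity in $e$, the action is then independent of $\tht$ on the whole of that box.

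Fix $e_0\in J$. For $\tht\in O$, let $c(\tht)<e_0$ be the largest critical value of $t\mapsto V(\tht+t\om)$ on $I(\tht,e_0)$. For $c(\tht)<e\leq e_0$, the set
$$
\{t\in I(\tht,e_0):V(\tht+t\om)<e\}
$$
is a single interval, whose endpoints are simple zeros of $V(\tht+t\om)-e$. Its action $s_\tht(e)$ is positive and analytic in $e$, and it equals $S(\tht,e)$ for $e$ near $e_0$. Let $e$ decrease to $c(\tht)$. There are two possibilities.
\begin{itemize}
\item If $c(\tht)$ is the minimum of $V(\tht+t\om)$ on the well, then $s_\tht(e)\to0$.
\item Otherwise, a critical point $t_c$ with value $c(\tht)$ cannot be a local minimum, since there would then be a higher local maximum in the well. So on at least one side of $t_c$ we have $0<c(\tht)-V(\tht+t\om)\leq C(t-t_c)^2$. By Fatou's lemma,
$$
s_\tht'(e)=\tfrac12\int(e-V(\tht+t\om))^{-1/2}dt\to\infty .
$$
\end{itemize}
In neither case does $s_\tht$ extend to a positive analytic function near $c(\tht)$.

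Now let $\tht,\tht'\in O$. The functions $s_\tht$ and $s_{\tht'}$ agree near $e_0$, and hence wherever both are defined. By the previous paragraph, this forces $c(\tht)=c(\tht')$. So there is a level $c<b$ such that $V(\tht+t\om)-c$ has a multiple zero for every $\tht\in O$. This contradicts Lemma \ref{sard}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(2)]
Morse functions form an open and dense subset of $\mathcal A_\rho$, and (X1) does not occur for them. It remains to consider (X2).

Fix a vector $v\in\R^d$ that is not parallel to $\om$, and put $m=d+2$. Let $\mathcal O$ be the open set of triples $(V,\tht,e)\in\mathcal A_\rho\times\T^d\times\R$ that define a simple well. On $\mathcal O$, consider the smooth map
$$
\mathcal J=(\partial_vS,\partial_v^2S,\dots,\partial_v^mS)\in\R^m .
$$
If some level of $V$ satisfies (X2), then $\mathcal J(V,\cdot,\cdot)$ has a zero.

We claim that the derivative of $\mathcal J$ with respect to $V$ is surjective at every point $(V,\tht_0,e)\in\mathcal O$. The variation of $S$ in a direction $W$ is
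$$
\delta S(\tht)=-\frac12\int_{I(\tht,e)}W(\tht+t\om)\,(e-V(\tht+t\om))^{-1/2}dt .
$$
This formula makes sense for all smooth $W$, and the $m$-jet of $\delta S$ at $\tht_0$ depends continuously on $W$ in the $C^m$ norm.

The flow has no periodic orbit. So there is a small flow box around $\tht_0$ which the wells of nearby phases cross only once, away from their endpoints. Take $W$ supported in this box, of the form $\chi(t)\psi(x)$, where $x$ is a transverse coordinate and $\chi\geq0$ is a bump function. Near $\tht_0$, the variation $\delta S$ is then $\psi$ times a non-vanishing smooth function. Hence the derivatives $\partial_v^j\delta S(\tht_0)$, $1\leq j\leq m$, can be prescribed at will. Trigonometric polynomials are dense in $C^m$, so the claim follows.

Thus $\mathcal J^{-1}(0)$ is a separable Banach submanifold of $\mathcal O$ of codimension $m$. Its projection to $\mathcal A_\rho$ is a smooth Fredholm map of index $d+1-m=-1$, so all of its points are critical. By the Sard--Smale theorem \cite{Sm}, the image is meagre.
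\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(3)]
We work in the plane, where
$$
V=2\cos\pi(\tht_1+\tht_2)\cos\pi(\tht_1-\tht_2).
$$
The critical points are isolated, so (X1) does not occur. The set $\{V\neq0\}$ is a checkerboard of open squares, and on each of them $\log|V|$ has a negative definite Hessian. We shall use that if $S(\cdot,e)$ is constant on an open set, then by analyticity it remains constant as the well is moved through simple wells.

\medskip
\emph{Case I: $-2<e<0$.}
Each component of $\{V<e\}$ is a strictly convex oval. The wells are its chords in the direction $\om$. They are all simple, and their action tends to zero as the chord approaches a tangent. So $S(\cdot,e)$ is nowhere locally constant.

\medskip
\emph{Case II: $e=0$.}
The wells are chords of a square. In suitable affine coordinates, this square is $(0,1)^2$, we have $-V=2\sin\pi x_1\sin\pi x_2$ on it, and the chords have a slope $\beta\in(0,1)$. The simple wells fall into three connected families.

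Two of the families cut off a corner, and their action tends to zero at that corner. The third family joins two opposite sides. Its action is a constant multiple of
$$
\int_0^1\big(\sin\pi x_1\,\sin\pi(x+\beta x_1)\big)^{1/2}dx_1,\qquad 0<x<1-\beta .
$$
This is a strictly concave function of $x$. So (X2) fails for all three families.

\medskip
\emph{Case III: $0<e<2$.}
Now $\{V\geq e\}$ is a $\Z^2$-periodic array of strictly convex, centrally symmetric ovals, and the wells are segments between them. Each oval has exactly two points of tangency with the direction $\om$. Let $n$ be a unit normal to $\om$. By symmetry, the positive numbers $\xi=|\partial_nV|$ and $\zeta=-\frac12\partial_\om^2V$ are the same at all points of tangency. A line in the direction $\om$ contains no two points that differ by a lattice vector. Hence it is tangent to at most two ovals.

Suppose that $S(\cdot,e)$ is constant on an open set of simple wells. Slide one of these wells in the direction $n$ for as long as it stays simple. Each endpoint remains on one oval, so the process stops at a limiting segment. This segment has positive length, because the action is constant. It has $n_0$ tangencies in its interior and $n_1$ at its ends, where $1\leq n_0+n_1\leq2$.

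Let $x>0$ be the distance from the moving well to the limiting line. Near a tangency, which we place at $t=0$, we have
$$
e-V=\pm\xi x+\zeta t^2+O(x^2+|xt|+|t|^3).
$$
The sign is $+$ at an interior tangency, where the moving line misses the oval. It is $-$ at an end, where the moving line cuts the oval. We insert this in the formula
$$
\frac{dS}{dx}=\frac12\int\partial_x(e-V)\,(e-V)^{-1/2}dt .
$$
An interior tangency is integrated over on both sides, and an end tangency on one side only. The rest of the well gives a bounded contribution. Hence
$$
\frac{dS}{dx}=\frac\xi{4\sqrt\zeta}\,\big(2n_0-n_1+o(1)\big)\log\frac1x\qquad\text{as }x\to0 .
$$
But $2n_0-n_1\neq0$ whenever $1\leq n_0+n_1\leq2$. This contradicts the constancy of $S$.

\medskip
Since there are no wells at the level $e=-2$, the proof is complete.
\end{proof}

\end{document}
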